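\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tv}{\tilde v}
\newcommand{\tE}{\tilde E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}

\title{Conical crests of steady water waves in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

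\begin{document}

\begin{abstract}
We prove that the Stokes corner of $120^\circ$ is not the only sharp crest admitted by the steady water wave equations in three dimensions. We construct a continuum of exact irrotational gravity flows, with water below air, that have the scale invariance of the Stokes corner flow but whose surface is a cone with a single highest point. No such flow can be axisymmetric. The proof rests on a logarithmic transformation to a strip and a linearization near the Stokes corner flow in weighted spaces.
\end{abstract}

\maketitle

\section{Introduction}

In 1880 Stokes \cite{Stokes} predicted that a steady gravity wave whose crest is a stagnation point has a corner of $120^\circ$ there. His reasoning was local, and one can separate two claims in it:
\begin{itemize}
\item[(i)] near such a crest the flow is asymptotically self-similar, with a velocity potential homogeneous of degree $3/2$;
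\item[(ii)] the only nontrivial self-similar flow with water below air is the flow in a wedge of $120^\circ$.
\end{itemize}
In two dimensions (ii) is an explicit computation, and all the difficulty lies in (i). The prediction was confirmed by Amick, Fraenkel and Toland \cite{AFT} and by Plotnikov \cite{Plotnikov}. Varvaruca and Weiss \cite{VW11} then gave a local proof that requires neither symmetry nor monotonicity. They also treated flows with vorticity \cite{VW12}, for which the remaining degenerate alternatives are studied in the recent preprints \cite{DY,DPY}. The deviation of an extreme wave from the corner flow was described by Amick and Fraenkel \cite{AF} and, for rotational waves, by Kozlov and Lokharu \cite{KL}.

Far less is known in three dimensions. Doubly periodic gravity waves were constructed by Iooss and Plotnikov \cite{IP} at small amplitude, while steep waves have been studied numerically; see, for instance, \cite{Roberts}. There is no stream function, and the methods above do not apply. Even (ii) becomes a nonlinear free boundary problem, now on the sphere. The Stokes wedge, whose crest is a horizontal line, is one solution. The question is whether there are others, and in particular whether a steady surface can rise to an isolated peak.

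The results we know of assume axial symmetry. Garabedian \cite{Garabedian} found a conical flow, but it describes a bubble, with water above air. Varvaruca and Weiss \cite{VW14} proved that this is the only nontrivial axisymmetric self-similar flow, so that there is no axisymmetric conical crest. Their classification was extended to flows with vorticity in \cite{DHP} and to compressible flows in \cite{DY2}. These results are consistent with (ii). To our knowledge the question has remained open without axial symmetry.

In this paper we show that (ii) is false in three dimensions. The method comes from \cite{KL}. There a logarithmic change of variables turns the corner into a half-strip, a substitution removes the surface displacement from the linearized problem, and the resulting operator is inverted in exponentially weighted spaces, the exponent lying in a spectral gap. In \cite{KL} this gives the asymptotics of a given solution. We use it to produce new solutions, by replacing the edge of the wedge with the almost-highest wave of Longuet-Higgins and Fox \cite{LHF}, on a scale proportional to the distance from the origin. Two new difficulties appear. One has to exclude a kernel of the three-dimensional linearization, for which variables do not separate. In addition, the boundary condition degenerates on two rays of the surface, where infinitely many short waves may accumulate.

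\section{Statement of the problem}

We consider a steady irrotational flow of an ideal fluid of unit density in the region $z<\eta(x,y)$. Surface tension is neglected and the gravitational constant equals $1$. If the origin is a stagnation point on the surface, then the velocity potential $\varphi$ solves
\begin{subequations}\label{sys}
\begin{alignat}{2}
\Delta\varphi&=0&\qquad&\text{for } z<\eta,\\
\varphi_z-\eta_x\varphi_x-\eta_y\varphi_y&=0&&\text{on } z=\eta,\label{kin}\\
|\nabla\varphi|^2+2z&=0&&\text{on } z=\eta.\label{bern}
\end{alignat}
\end{subequations}
The pressure relative to the atmosphere is $p=-z-\frac12|\nabla\varphi|^2$. In the cylindrical coordinates $x=\varrho\sin\Theta$, $z=-\varrho\cos\Theta$ the Stokes corner flow is
\[
\varphi_0=\tfrac23\varrho^{3/2}\sin\tfrac32\Theta,\qquad |\Theta|<\tfrac\pi3,\qquad \eta_0=-|x|/\sqrt3 .
\]

\begin{theorem}\label{main}
There exist $\eps_0>0$ and pairwise distinct solutions $(\varphi_\eps,\eta_\eps)$, $0<\eps<\eps_0$, of \eqref{sys} with the following properties.
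\begin{itemize}
\item[(a)] The functions $\varphi_\eps$ and $\eta_\eps$ are positively homogeneous of degrees $3/2$ and $1$. Both are even in $y$, while $\varphi_\eps$ is odd and $\eta_\eps$ is even in $x$.
\item[(b)] Away from the origin both functions are locally of class $C^{1,3/8}$, and for $y\ne0$ they are $C^\infty$. For $\varphi_\eps$ this holds up to the surface.
\item[(c)] We have $\eta_\eps<0$ except at the origin, which is the only stagnation point of the flow. The pressure is positive below the surface.
\item[(d)] As $\eps\to0$, we have $\eta_\eps\to\eta_0$ uniformly on the unit circle, and
\[
\eta_\eps(0,y)=-(1+o(1))\,\eps^{2/3}|y|.
\]
\end{itemize}
\end{theorem}

By (b) the velocity is continuous, and the boundary conditions hold pointwise away from the apex. Each of these flows is its own blow-up limit at the origin, and by (c) none is a wedge. Thus the local theorem on the $120^\circ$ corner has no three-dimensional counterpart, even for symmetric Lipschitz graphs with positive pressure beneath them.

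Like the Stokes corner flow, our solutions are unbounded. We do not decide whether they occur at the crests of periodic or solitary waves. The limited smoothness at $y=0$ leaves room for oscillations similar to the diverging waves of a Kelvin wake. We expect these to be present, but we neither prove nor use this.

The remaining sections contain the proof of Theorem \ref{main}.

\section{The almost-highest wave}

Let $\Pi=\{\re X>0\}$. All holomorphic functions on $\Pi$ below are real on the positive axis, and their boundary values are taken at $X=i\xi$, $\xi>0$. For a function $F$ of $X$ or of $\xi$, let $[F]_R$ be the $C^{1/8}$ norm of $F(R\,\cdot)$ on the set $\frac12\le|X|\le2$. We write $F=\OO(|X|^a)$ if $[F]_R\le CR^a$ in the range of $R$ under consideration. The same notation is used near the origin in other variables. On a strip, $\OO(e^{-a|t|})$ refers to $C^{1/8}$ norms on pieces of unit length. The plain symbol $O$ denotes a pointwise bound.

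We put
\begin{equation}\label{H}
\cC F(X)=\frac2\pi\int_0^\infty\frac{XF(u)}{X^2+u^2}\,du,\qquad
HF(\xi)=\frac1\pi\int_0^\infty\frac{F(\xi e^u)-F(\xi e^{-u})}{\sinh u}\,du,
\end{equation}
so that $\cC F=F+iHF$ on the boundary. Let $a,c\in(-1,1)$. By Privalov's theorem and the decay of the kernel, $\cC$ preserves the property of being $\OO(|X|^a)$ for $|X|\le1$ and $\OO(|X|^c)$ for $|X|\ge1$. By reflection and Liouville's theorem, a holomorphic function $v$ with these bounds equals $\cC\re v$.

Let $L^2_a=L^2(\R_+,\xi^{-2a-1}d\xi)$, where $0<a<1$. Since $H\xi^k=\tan(\pi k/2)\xi^k$ for $|\re k|<1$, the Mellin transform gives
\begin{equation}\label{norms}
\|HF\|_{L^2_a}\le\max\big(1,\tan\tfrac{\pi a}2\big)\|F\|_{L^2_a},\qquad
\Big\|\frac1\xi\int_0^\xi F\Big\|_{L^2_a}\le\frac{\|F\|_{L^2_a}}{1+a}.
\end{equation}

The inclination $\vartheta$ of the almost-highest wave solves Nekrasov's equation on a half-line,
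\begin{equation}\label{nek}
\vartheta=\tfrac13H\log Q,\qquad Q(\xi)=1+\int_0^\xi\sin\vartheta .
\end{equation}
This flow was computed in \cite{LHF} and studied rigorously by McLeod \cite{McLeod}. We need an explicit lower bound for $Q$, and so we give a direct construction.

\begin{proposition}\label{inner}
Equation \eqref{nek} has a solution with $0\le\vartheta<\pi/3$ and $Q>\xi/4$, such that $\vartheta\to\pi/6$ as $\xi\to\infty$. All derivatives of $\vartheta$ and $\xi/Q$ with respect to $\log\xi$ are bounded.
\end{proposition}

\begin{proof}
For $\vartheta\in L^2_{1/2}$ define $Q$ as in \eqref{nek}, but with $\vartheta$ truncated to $[0,\pi/2]$. Let $\bar Q=\max(Q,\xi/4)$. Then $0\le\log\bar Q\le\log(1+\xi)$, so that $\log\bar Q\in L^2_{1/2}$. Moreover,
\[
|\log\bar Q_1-\log\bar Q_2|\le\frac4\xi\int_0^\xi|\vartheta_1-\vartheta_2|.
\]
By \eqref{norms} the map $\vartheta\mapsto\frac13H\log\bar Q$ is a contraction of $L^2_{1/2}$ with constant $8/9$. Let $\vartheta$ be its fixed point. As a function of $\log\xi$, the function $\log\bar Q$ is nondecreasing and $4$-Lipschitz. Hence $\vartheta$ is continuous and nonnegative by \eqref{H}.

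Suppose that $\xi_1$ is the first point where $Q=\xi/4$. Then $\bar Q(\xi_1e^u)\ge e^u\bar Q(\xi_1e^{-u})$ for $u>0$, and so
\[
\vartheta(\xi_1)\ge\frac1{3\pi}\int_0^\infty\frac{u\,du}{\sinh u}=\frac\pi{12}.
\]
This gives $Q'(\xi_1)\ge\sin\frac\pi{12}>\frac14$, which is impossible at a first contact. Thus $\bar Q=Q>\xi/4$.

Together with $Q'\le1$ this implies $Q(\xi e^u)/Q(\xi e^{-u})\le\min(e^{8u},4e^{2u})$. Splitting the integral at $u=\frac14$, we find
\[
\vartheta\le\frac\pi6+\frac1{3\pi}\int_0^\infty\frac{\min(6u,\log4)}{\sinh u}\,du
\le\frac\pi6+\frac{\frac32+\log4\cdot\log\coth\frac18}{3\pi}<\frac\pi6+\frac{4.4}{3\pi}<\frac\pi3 .
\]
The truncation is therefore inactive and \eqref{nek} holds. The bounds for derivatives follow by induction from Privalov's theorem and the identity $\xi(\log Q)'=(\xi/Q)\sin\vartheta$.

For $\xi\ge1$ we have $Q(\xi e^u)/Q(\xi e^{-u})\ge\max(1,e^u/8)$, so that $\vartheta\ge c>0$ there. Any limit of $(\vartheta(R\,\cdot),Q(R\,\cdot)/R)$ as $R\to\infty$ thus satisfies $c\le\vartheta\le\pi/3$ and, after an integration by parts,
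\[
\vartheta(\xi)=\frac1{3\pi}\int_0^\infty\log\Big|\frac{\xi+u}{\xi-u}\Big|\,\frac{\sin\vartheta(u)}{\int_0^u\sin\vartheta}\,du .
\]
It is proved in \cite{AFT} that $\pi/6$ is the only solution of this equation with $\inf\vartheta>0$ and $\sup\vartheta\le\pi/3$. Hence $\vartheta\to\pi/6$.
\end{proof}

We will use this solution through the function $\Omega=\frac13\cC\log(\xi/2Q)$. On the boundary $e^{3\re\Omega}=\xi/2Q$ and $\im\Omega=\frac\pi6-\vartheta$. Therefore
\begin{equation}\label{Omegaeq}
\re(X\Omega_X)+\cN(e^\Omega-1)=0,\qquad
\cN(E):=\tfrac23|1+E|^2\re\big(e^{i\pi/3}(1+E)\big)-\tfrac13 .
\end{equation}
By Proposition \ref{inner}, $\re\Omega$ is bounded above, $X\Omega_X=\OO(1)$, and
\begin{equation}\label{Omegaas}
\Omega=\tfrac13\log\tfrac X2+\OO(|X|^{1/2})\ \text{ for }|X|\le1,\qquad
[\Omega]_R+[X\Omega_X]_R\to0\ \text{ as }R\to\infty .
\end{equation}
The dilates $\Omega(X/\eps)$ also solve \eqref{Omegaeq}. The linearization of \eqref{Omegaeq} at $\Omega(X/\eps)$ is $\re(Xv_X)+T_\eps v$, where
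\[
T_\eps v=\frac\xi{Q_\eps}\big(\sin\vartheta_\eps\re v-\tfrac13\cos\vartheta_\eps\im v\big),\qquad
\vartheta_\eps=\vartheta(\xi/\eps),\quad Q_\eps=\eps Q(\xi/\eps).
\]
The limiting cases are $T_0$, for which $\vartheta_0=\pi/6$ and $Q_0=\xi/2$, and $T_\infty=0$.

For $\eps=0$ the function $X^k$ solves the linearized equation when $\tan(\pi k/2)=\sqrt3(1+k)$. The first positive root is $k=\tau_1-1\approx0.8$, where $\tau_1$ is the exponent in \cite{KL}. We work with the weight $|X|^{1/2}$, whose exponent lies in the gap below this root.

\begin{lemma}\label{liouville}
Let $\eps\in[0,\infty]$. If $v\in C^1(\overline\Pi\setminus\{0\})$ is holomorphic, $v=\OO(|X|^{1/2})$ on $\Pi$, and $\re(Xv_X)+T_\eps v=0$ on the boundary, then $v=0$.
\end{lemma}

\begin{proof}
Let $F=\re v$. If $\eps=\infty$, then $F$ is constant and hence zero. Otherwise the equation integrates to
\[
F=\frac1{3Q_\eps}\int_0^\xi\cos\vartheta_\eps\,HF .
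\]
Since $Q_\eps>\xi/4$, it follows from \eqref{norms} that the operator on the right has norm less than $1$ on $L^2_a$ for all $a$ close to $\frac12$. It is then a contraction of $L^2_{1/2-\delta}+L^2_{1/2+\delta}$ for a small $\delta>0$. This space contains $F$, so that $F=0$.
\end{proof}

\section{Reformulation of the problem}

\subsection{Logarithmic transformation and flattening}

Let $r$ be the distance to the origin. We look for $\varphi=r^{3/2}f$, where $f$ is defined on a domain $D$ of the unit sphere. On the sphere we use the stereographic coordinate $w$, given by
\[
y+ix=\frac{2w}{1+|w|^2},\qquad -z=h:=\frac{1-|w|^2}{1+|w|^2}.
\]
For the Stokes flow $D$ is a lens with corners at $w=\pm1$. The transformation $\zeta=\frac32\log\frac{1+w}{1-w}$ maps it onto the strip
\[
S=\{\zeta=t+i\sigma:\ |\sigma|<\pi/2\}.
\]
Its inverse is $w_0=\tanh(\zeta/3)$, and $\Theta=\frac23\sigma$, $y/\varrho=\sinh\frac23t$.

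We parametrize the unknown domain by the same strip. The map $X=1/\cosh\zeta$ identifies even holomorphic functions on $S$ with holomorphic functions on $\Pi$. Given such a function $E=e^\omega-1$ and a number $b\in\R$, we set
\begin{equation}\label{w}
w(\zeta)=e^b\int_0^\zeta(1+E)\,w_0'\,d\zeta,\qquad J=\frac{4|w'|^2}{(1+|w|^2)^2}.
\end{equation}
The metric of the sphere is $J|d\zeta|^2$. Thus \eqref{sys} becomes
\begin{gather}
-\Delta f=\mu Jf\ \text{ in }S,\qquad f_\sigma=0\ \text{ on }\partial S,\label{eig}\\
\mu=\tfrac{15}4,\qquad B:=f_t^2/J+\tfrac94f^2-2h=0\ \text{ on }\partial S.\label{B}
\end{gather}
We take $f$ even in $t$ and odd in $\sigma$. The Stokes flow corresponds to $(E,b)=0$, with
\begin{equation}\label{stokes}
J_0=\tfrac49\sech^2\tfrac23t,\qquad f_0=\tfrac23\sech^{3/2}(\tfrac23t)\sin\sigma,\qquad h_0=\sech(\tfrac23t)\cos\tfrac23\sigma .
\end{equation}

By symmetry it is enough to consider $B$ on the half-line $\sigma=-\pi/2$, $t>0$. There $X=i\xi$ with $\xi=1/\sinh t$, and $-\tanh t\,\partial_t=\xi\partial_\xi$. The equation $B_t=0$, multiplied by $J\tanh t/(2f_t^2)$, reads
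\begin{equation}\label{eq}
\re(X\omega_X)+\cG=0,\qquad
\cG:=\tanh t\Big(\frac{f_{tt}}{f_t}-\partial_t\log\frac{|w_0'|}{1+|w|^2}+\frac{9Jf}{4f_t}-\frac{Jh_t}{f_t^2}\Big).
\end{equation}

This equation has two singular points. The point $X=0$ corresponds to the ends of the strip, that is, to the edge of the wedge. The point $X=\infty$ corresponds to $\zeta=\pm i\pi/2$, where $f_t=0$ and the velocity is radial. We call these the radial points. Near the lower one we use the variable $s=\zeta+i\pi/2$, for which $X=i/\sinh s$. Values at $s=0$ are marked by an asterisk.

The rest of the construction has three steps.

\smallskip\noindent\textbf{Principal parts.} We show that \eqref{eq} reduces to \eqref{Omegaeq} near $X=0$ and to the real part of an ordinary differential equation near $X=\infty$. The remainder depends smoothly on $E$ in a weak norm.

\smallskip\noindent\textbf{Linear theory.} We solve the linear differential equation explicitly, which gives the Fredholm index. We then prove that the linearization at the Stokes flow has no kernel.

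\smallskip\noindent\textbf{The nonlinear problem.} We solve \eqref{eq} near $\Omega(X/\eps)$, after removing the quadratic terms at $X=\infty$.

\subsection{Principal parts of the equation}

Let $\cW$ be the Banach space of holomorphic functions $E$ such that $E=\OO(|X|^{-1/24})$ for $|X|\le1$, $E=E_*+\OO(|X|^{-2/3})$ for $|X|\ge1$, and
\begin{equation}\label{prim}
\int_0^s(E-E_*)\,ds=ics^2+\OO(|s|^{7/3})\quad\text{for }|s|\le\tfrac12
\end{equation}
with some $c\in\R$. Here and in similar definitions, the norm is the sum of the absolute values of the coefficients and the best constants in the remainders. Let $Y$ be the space of real functions $F(\xi)$ with
\begin{equation}\label{Y}
F=\OO(\xi^{1/2})\ \text{ for }\xi\le1,\qquad F=F_*+\OO(\xi^{-3/4})\ \text{ for }\xi\ge1 .
\end{equation}
We fix a smooth function $\chi(\xi)$ equal to $1$ for $\xi\le1$ and to $0$ for $\xi\ge2$, and we write $\tE=(E-E_*)/(1+E_*)$.

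\begin{proposition}\label{structure}
For $(E,b)$ near the origin of $\cW\times\R$, problem \eqref{eig} has a solution $(\mu,f)$ close to $(\frac{15}4,f_0)$ such that, as $t\to+\infty$,
\begin{equation}\label{a}
f=ae^{-t}\sin\sigma+\OO(e^{-2t}),\qquad a^2=\frac{512}9\,\frac{e^{3b}w_+}{(1+w_+^2)^4},\qquad w_+:=w(+\infty).
\end{equation}
This expansion may be differentiated twice. The quotients $f/(\sech t\sin\sigma)$ on $S$ and $f_t/(\sech t\tanh t)$ on $\partial S$ are bounded away from zero. Furthermore,
\begin{equation}\label{decomp}
\cG=\chi\,\cN(E)+(1-\chi)\re\big[\Lambda X(\tE+\tE^2)+\beta\tE\big]+\cR .
\end{equation}
Here $\cR\in Y$ and the real numbers $\Lambda$, $\beta$, $\mu$ and $B_*=\frac94f_*^2-2h_*$ are smooth functions of $(E,b)$. At the origin
\[
\cR=0,\qquad \Lambda=\lambda_0:=\tfrac{3\sqrt3}4,\qquad\beta=1,\qquad B_*=0 .
\]
\end{proposition}

\begin{proof}
We have $w'=\OO(e^{-5|t|/8})$, and hence $J=\OO(e^{-|t|})$. Consider the space of functions
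\[
c\sech t\sin\sigma+\OO(e^{-2|t|})
\]
with the parities of $f$, the remainder being estimated together with two derivatives. The odd Neumann modes of the strip are $\sin\sigma,\sin3\sigma,\dots$. Therefore the inverse Neumann Laplacian maps data $\OO(e^{-2|t|})$ with these parities into this space. The operator $(-\Delta)^{-1}J_0$ is compact there, since $J_0=\OO(e^{-4|t|/3})$. Its eigenvalue $\frac4{15}$ is algebraically simple, because the problem is symmetric and $f_0>0$ for $\sigma>0$.

Perturbation theory now gives $(\mu,f)$, depending smoothly on $(E,b)$. We normalize $f$ by \eqref{a} with $a>0$, which agrees with the value $a^2=32/9$ for $f_0$. The bounds for the two quotients are inherited from $f_0$.

It remains to expand $\cG$ at the two singular points. Every coefficient and remainder below is obtained by applying bounded linear maps, products and quotients with nonvanishing denominators. It therefore depends smoothly on $(E,b)$.

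\emph{The end of the strip.} On $\sigma=-\pi/2$ we have, as $t\to+\infty$,
\[
w=w_++\OO(e^{-5t/8}),\qquad w'=\tfrac43e^{b+i\pi/3}e^{-2t/3}(1+E)\big(1+\OO(e^{-2t/3})\big).
\]
The first three terms in $\cG$ add up to $-1+\frac23+\OO(e^{-t/2})$. For the last one we use $h_t=-4\re(\bar ww')/(1+|w|^2)^2$ and $\frac58-\frac3{24}=\frac12$ to get
\[
-\frac{Jh_t}{f_t^2}=\frac{16(4/3)^3e^{3b}w_+}{a^2(1+w_+^2)^4}\,|1+E|^2\re\big(e^{i\pi/3}(1+E)\big)+\OO(e^{-t/2}).
\]
By \eqref{a} the constant factor equals $\frac23$. Thus $\cG=\cN(E)+\OO(\xi^{1/2})$.

\emph{The radial point.} Let $P=\int_0^s\tE\,ds$ and $P_1=\int_0^sP\,ds$. By \eqref{prim} and an integration by parts in \eqref{w}, the function $w$ is a quadratic polynomial in $s$ up to $\OO(|s|^{7/3})$. Consequently,
\[
\mu Jf=2\mu J_*f_*\re\tE+(\text{an affine function})+\OO(|s|^{4/3}).
\]
The function $f_1=-\im s\,\im P-\re P_1$ is even in $t$, solves $-\Delta f_1=2\re\tE$, and satisfies the Neumann condition on $\im s=0$. The affine term is produced by a cubic polynomial in $\im s$ that also satisfies the Neumann condition.

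We subtract this polynomial and $\mu J_*f_*f_1$ from $f$ and reflect evenly. The pointwise Schauder estimate shows that the result is a harmonic cubic polynomial plus a remainder whose derivatives of order $j\le2$ are $\OO(|s|^{10/3-j})$. On the boundary $\partial_tf_1=-\re P=\OO(t^{7/3})$ and $\partial_t^2f_1=-\re\tE$. Since $f$ is even in $t$, we obtain there
\[
f=f_*+\OO(t^2),\qquad f_t=\kappa t\big(1+\OO(t^{4/3})\big),\qquad f_{tt}=\kappa-\mu J_*f_*\re\tE+\OO(t^{4/3}),
\]
where $\kappa=(f_{tt})_*$. The symmetry $w(-\bar\zeta)=-\overline{w(\zeta)}$ gives, with real constants $g$ and $h_2$,
\[
J=J_*|1+\tE|^2\big(1+\OO(t^2)\big),\qquad h_t=g\im\tE+h_2t(1+\re\tE)+\OO(t^2).
\]
We insert these formulas into $\cG$ and use that $\tE=\OO(t^{2/3})$ and
\[
|1+\tE|^2\im\tE=\im(\tE+\tE^2)+\OO(t^2).
\]
The result is
\[
\cG=\re\big[\Lambda X(\tE+\tE^2)+\beta\tE\big]+\mathrm{const}+\OO(t),
\]
where
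\[
\Lambda=\frac{gJ_*}{\kappa^2},\qquad\beta=\Big(\frac92-\mu\Big)\frac{J_*f_*}\kappa-\frac{3J_*h_2}{\kappa^2}.
\]
This proves \eqref{decomp}. For the Stokes flow $J_*=\kappa=\frac49$, $f_*=-\frac23$, $h_2=-\frac29$ and $g=(J_*(1-h_*^2))^{1/2}=1/\sqrt3$. Hence $\Lambda=\lambda_0$ and $\beta=-\frac12+\frac32=1$. Finally, $\cG=\cN(0)=0$ for this flow, so that $\cR=0$.
\end{proof}

\subsection{The model linear problem}

Let $\cY$ be the space of holomorphic functions on $\Pi$ that satisfy \eqref{Y} with $|X|$ in place of $\xi$. The map $\re:\cY\to Y$ is an isomorphism, as one sees by subtracting a multiple of $X/(1+X)$ and applying $\cC$. For $v\in\cY$ and $\lambda\in[1,2]$ we put
\[
\tv=v-v_*,\qquad M_\lambda v=Xv_X+\Big(\lambda X+\frac X{1+X}\Big)\tv .
\]
Let $\cX_\lambda=\{v\in\cY:M_\lambda v\in\cY\}$, with the graph norm. Note that $\lambda_0\in(1,2)$ and that
\begin{equation}\label{graph}
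X(v_X+\lambda\tv)\in\cY\quad\text{for }v\in\cX_\lambda .
\end{equation}
Elements of $\cX_\lambda$ may contain the oscillating tail $e^{-\lambda X}/X$. This is why the space depends on $\lambda$.

\begin{lemma}\label{model}
The map $v\mapsto(\re M_\lambda v,v_*)$ is an isomorphism of $\cX_\lambda$ onto $Y\times\R$, with bounds uniform in $\lambda\in[1,2]$. The union of the unit balls of the spaces $\cX_\lambda$ is precompact in $\cW$.
\end{lemma}

\begin{proof}
Let $F\in\cY$ and $v_*\in\R$ have norms at most $1$. In terms of $U=(1+X)\tv$, the equation $M_\lambda v=F$ with $v(0)=0$ is
\[
U_X+\lambda U=F_*+F_1,\qquad U(0)=-v_*,\qquad F_1:=\frac{1+X}XF-F_* .
\]
Here $F_1=\OO(|X|^{-1/2})$ for $|X|\le1$, and $F_1=\OO(|X|^{-3/4})$ everywhere. The unique solution is
\[
U=-v_*e^{-\lambda X}+\frac{F_*}\lambda(1-e^{-\lambda X})+\int_0^Xe^{-\lambda(X-X')}F_1(X')\,dX' .
\]
On the segment of integration the exponential has modulus at most $1$. Hence
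\[
|U-U(0)|\le C\min(|X|^{1/2},|X|^{1/4}),
\]
and the equation gives $v=\OO(|X|^{1/2})$ for bounded $X$.

For the H\"older bound at infinity let $d\in\overline\Pi$. The difference $U(X+d)-U(X)$ is $O(|d|^{1/4})$ when $|X|=2|d|$. For $|X|\ge2|d|$ it solves the same differential equation with a right-hand side $O(|d|^{1/8}|X|^{-7/8})$. Integrating along rays, we find that it is $O(|d|^{1/8}|X|^{1/8})$. Thus $U=\OO(|X|^{1/4})$ for $|X|\ge1$, and $v\in\cY$. This proves the first claim.

Since $Xv_X=-\tanh s\;v_s$, relation \eqref{graph} gives
\[
\lambda\tv=-i\sinh s\,\big(\tanh s\;v_s+c+\OO(|s|^{3/4})\big),\qquad c\in\R .
\]
An integration by parts yields \eqref{prim} for $v$, with the remainder $\OO(|s|^{11/4})$. So all the exponents in the definition of $\cW$ are strictly improved. In addition, $v$ is bounded in $C^{1,1/8}$ on compact subsets of $\overline\Pi\setminus\{0\}$. The second claim follows.
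\end{proof}

\subsection{Linearization near the Stokes corner flow}

In this subsection a dot denotes the derivative at $(E,b)=0$ in the direction $(v,b)$.

\begin{proposition}\label{kernel}
Let $(v,b)\in\cX_{\lambda_0}\times\R$ satisfy $\re(Xv_X)+\dot\cG=0$ and $\dot\mu=\dot B_*=0$. Then $(v,b)=0$.
\end{proposition}

\begin{proof}
The assumptions mean that $\dot B=0$ on $\partial S$. Letting $t\to+\infty$, we get $\dot w_+=0$. We regard $V=\dot w/w_0'$ as a vector field on $S$. As in \cite{KL}, we remove the displacement of the domain by passing to
\[
\phi=\dot f-V\cdot\nabla f_0 ,
\]
which is the variation of $f$ at a fixed point of the sphere.

\emph{Bounds for $\phi$.} Since $\dot w=-\int_\zeta^{+\infty}(b+v)w_0'$, we have $V=-\frac32b+O(e^{-t/2})$ as $t\to+\infty$. By \eqref{a}, $\dot f=\frac32bf_0+O(e^{-2t})$. The leading terms cancel, so that $\phi=O(e^{-3|t|/2})$ for large $|t|$, together with two derivatives. Near the radial point $\dot f\in C^2$ and $V\in C^1$, while $V''=O(|s|^{-5/4})$ by \eqref{graph} and $\nabla f_0=O(|s|)$. Hence $\phi$ is $C^1$ there, with second derivatives $O(|s|^{-1/4})$.

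\emph{The problem in the wedge.} Since $\dot\mu=0$, the function $\Phi=r^{3/2}\phi$ is harmonic in the Stokes wedge. It vanishes for $\Theta=0$. Let $N$ be the outward normal displacement of the face $\Theta=\pi/3$. This face is flat, the velocity on it is $\sqrt\varrho$ in the direction of increasing $\varrho$, and $|\nabla\varphi_0|^2=\varrho$ everywhere. The linearized conditions \eqref{kin} and \eqref{bern} are therefore
\begin{equation}\label{linbc}
\varrho^{-1}\Phi_\Theta=(\sqrt\varrho\,N)_\varrho,\qquad\sqrt\varrho\,\Phi_\varrho+\tfrac{\sqrt3}2N=0\qquad(y\neq0).
\end{equation}
Thus $\Phi_\Theta=-\frac2{\sqrt3}(\varrho\partial_\varrho)^2\Phi$ on this face.

Write $\Phi=\varrho^{3/2}G(y/\varrho,\Theta)$. For large $|y|$, the function $G$ and its derivatives of order at most two with respect to $y\partial_y$ and $\partial_\Theta$ are $O(|y|^{-3/4})$. For bounded $y$ the function $G$ is $C^1$, with second derivatives $O(|y|^{-1/4})$. In particular,
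\begin{equation}\label{sob}
G\in H^2(\R_y),\qquad yG_y,\ G_\Theta\in H^1(\R_y),
\end{equation}
uniformly in $\Theta$, and the boundary condition holds across $y=0$ in the sense of distributions.

Let $\hat G(k,\Theta)$ be the Fourier transform of $G$ in $y$. It is real, since $G$ is even. Put $\Psi(\tau,\Theta)=e^{5\tau/2}\hat G(e^\tau,\Theta)$. For $k>0$ the Fourier transform of $\Phi$ is $k^{-5/2}\Psi(\log k\varrho,\Theta)$. Hence
\begin{equation}\label{Psi}
\Psi_{\tau\tau}+\Psi_{\Theta\Theta}=e^{2\tau}\Psi,\qquad
\Psi|_{\Theta=0}=0,\qquad
\big(\Psi_\Theta+\tfrac2{\sqrt3}\Psi_{\tau\tau}\big)\big|_{\Theta=\pi/3}=0 .
\end{equation}
Both $\Psi$ and its trace are locally of class $H^2$. By \eqref{sob} and Plancherel's theorem, the integrals
\[
\int_\R e^{-3\tau}|\nabla\Psi|^2\,d\tau\qquad\text{and}\qquad m(\Theta):=\int_\R e^{-\tau}\Psi^2\,d\tau=\int_0^\infty k^3\hat G^2\,dk
\]
are bounded for $0\le\Theta\le\pi/3$.

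\emph{An identity of Rellich type.} The vector field $Z=e^{-3\tau}(\cos3\Theta,-\sin3\Theta)$ is conformal, and it is tangent to the lines $\Theta=0$ and $\Theta=\pi/3$. From \eqref{Psi} we get
\[
\operatorname{div}\Big[(Z\cdot\nabla\Psi)\nabla\Psi-\tfrac12\big(|\nabla\Psi|^2+e^{2\tau}\Psi^2\big)Z\Big]=2e^{-\tau}\Psi^2\cos3\Theta .
\]
The flux through $\Theta=0$ vanishes. The flux density on $\Theta=\pi/3$ is $\frac2{\sqrt3}e^{-3\tau}\Psi_\tau\Psi_{\tau\tau}$. We integrate against a cut-off function of $\tau/L$ and let $L\to\infty$, which the above bounds allow. This gives
\begin{equation}\label{rellich}
\sqrt3\int_\R e^{-3\tau}\Psi_\tau^2(\tau,\tfrac\pi3)\,d\tau
=2\int_0^{\pi/6}\big(m(\Theta)-m(\tfrac\pi3-\Theta)\big)\cos3\Theta\,d\Theta .
\end{equation}

We claim that $m$ is nondecreasing. For $\Theta<\pi/3$, interior estimates show that the functions in \eqref{sob} lie in every Sobolev space. We may thus differentiate $m$ and integrate by parts:
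\[
\tfrac12m''=\int_\R e^{-\tau}\Big(\Psi_\Theta^2+e^{2\tau}\Psi^2+\big(\Psi_\tau-\tfrac12\Psi\big)^2\Big)d\tau-\tfrac14m\ \ge\ -\tfrac14m .
\]
Let $u=\sin(\Theta/\sqrt2)$, which is positive and increasing on $(0,\pi/3)$. Then $m'u-mu'$ is nondecreasing and vanishes at $\Theta=0$. Hence $m'\ge0$.

The left-hand side of \eqref{rellich} is nonnegative and the right-hand side is nonpositive. So $m$ is constant, and $m=m(0)=0$. Thus $\Phi=0$, and $N=0$ by \eqref{linbc}. This means that the bounded holomorphic function $V$ is real on $\partial S$, so that $V=V(0)=0$. Therefore $v+b=0$. Since $v$ vanishes at $X=0$, we conclude that $b=0$ and $v=0$.
\end{proof}

\subsection{The nonlinear problem}

Our approximate solution is $\omega_\eps=\Omega(X/\eps)/(1+X)^2$. By \eqref{Omegaas},
\[
\sup_{R>0}\ \min(1,R)^{1/24}\big([\Omega]_{R/\eps}+[X\Omega_X]_{R/\eps}\big)\to0\quad\text{as }\eps\to0 .
\]
Consequently,
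\begin{equation}\label{approx}
\omega_\eps-\Omega(X/\eps)=o(1)\,\OO(|X|^{1/2})\ \text{ for }|X|\le2,\qquad
\omega_\eps=o(1)\,\OO(|X|^{-2})\ \text{ for }|X|\ge1,
\end{equation}
and the same holds after applying $X\partial_X$. Moreover, $e^{\omega_\eps}-1\to0$ in $\cW$.

We look for a solution of the form
\begin{equation}\label{ansatz}
\omega=\omega_\eps+v+\tfrac32(\tv^2-v_*^2),\qquad E=e^\omega-1,\qquad v\in\cX_\lambda .
\end{equation}
The quadratic term vanishes at $X=0$. It is a normal form correction, needed because $X\tv^2$ decays too slowly to lie in $\cY$. It goes back to the observation of Davies \cite{Davies} that the plane problem becomes solvable when $\sin\vartheta$ is replaced by $\frac13\sin3\vartheta$.

The frequency $\Lambda$ in \eqref{decomp} depends on the solution. For the moment we replace it by the parameter $\lambda$ and define
\begin{align*}
\cF_{\eps,\lambda}(v,b)&=\big(\chi A_0+(1-\chi)\re(A_\infty+\beta\tE)+\cR,\ \ \mu-\tfrac{15}4,\ \ B_*\big),\\
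A_0&=\re(X\omega_X)+\cN(E),\qquad A_\infty=X\omega_X+\lambda X(\tE+\tE^2).
\end{align*}
A zero of $\cF_{\eps,\lambda}$ for which $\Lambda=\lambda$ solves \eqref{eig} and \eqref{B}.

\begin{lemma}\label{nonlinear}
For small $\eps$ and $\lambda\in[1,2]$, the map $\cF_{\eps,\lambda}$ is of class $C^2$ from a ball of fixed radius in $\cX_\lambda\times\R$ to $Y\times\R^2$, with uniform bounds. As $\eps\to0$, we have $\cF_{\eps,\lambda}(0)\to0$ and $\|D\cF_{\eps,\lambda}(0)-L_{\eps,\lambda}\|\to0$ uniformly in $\lambda$, where
\[
L_{\eps,\lambda}(v,b)=\Big(\re(Xv_X)+\chi T_\eps v+(1-\chi)\re\big[(\lambda X+1)\tv\big]+\dot\cR,\ \ \dot\mu,\ \ \dot B_*\Big).
\]
\end{lemma}

\begin{proof}
We have $1+\tE=\exp(\omega_\eps+\tv+\frac32\tv^2)$, so that $\tE=\tv+\OO(|s|^{3/2})$ near the radial point. By Lemma \ref{model} the map $v\mapsto E\in\cW$ is smooth with uniform bounds, and $\|E\|_\cW\le C\|v\|+o(1)$. Its derivative at $v=0$ is multiplication by $e^{\omega_\eps}$, which differs from the inclusion $\cX_\lambda\subset\cW$ by $o(1)$. Proposition \ref{structure} now takes care of $\cR$, $\mu$, $B_*$ and $(1-\chi)\beta\tE$.

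By \eqref{Omegaeq}, $A_0$ vanishes when $\omega=\Omega(X/\eps)$. For $|X|\le2$ the difference $\omega-\Omega(X/\eps)$ and its $X\partial_X$ derivative are $\OO(|X|^{1/2})$, while $e^{\Omega(X/\eps)}=\OO(1)$ uniformly in $\eps$. Thus $\chi A_0\in Y$ is a smooth function of $v$ with uniform bounds.

Finally, $e^{2u}-e^u=u+\frac32u^2+O(u^3)$. Hence, with entire functions $F_1$ and $F_2$,
\[
A_\infty=(1+3\tv)\,X(v_X+\lambda\tv)+\lambda X\tv^3F_1(\tv)+X\partial_X\omega_\eps+\lambda X\omega_\eps F_2(\tv,\omega_\eps).
\]
The first term is controlled by \eqref{graph}, and the others are $\OO(|X|^{-1})$ for $|X|\ge1$. The statements about the value and the derivative at the origin follow from these formulas and \eqref{approx}.
\end{proof}

The next proof follows a compactness scheme that is standard in gluing constructions.

\begin{lemma}\label{inverse}
There exists $\delta>0$ such that the operators $L_{\eps,\lambda}$ with $0<\eps\le\delta$ and $|\lambda-\lambda_0|\le\delta$ have uniformly bounded inverses.
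\end{lemma}

\begin{proof}
We can write
\begin{equation}\label{L}
L_{\eps,\lambda}(v,b)=\big(\re M_\lambda v+\chi T_\eps v,\ v_*,\ b\big)+K_\lambda(v,b),
\end{equation}
where $K_\lambda:\cW\times\R\to Y\times\R^2$ is uniformly bounded. For a fixed $\eps>0$ the coefficients of $T_\eps$ are $\OO(\xi)$, so that $\chi T_\eps:\cW\to Y$ is bounded too. By Lemma \ref{model}, $L_{\eps,\lambda}$ is Fredholm of index zero. It thus suffices to prove a uniform lower bound.

Suppose that there is none. Then there exist $\eps_n\to0$, $\lambda_n\to\lambda_0$ and $(v_n,b_n)$ of norm $1$ such that $L_{\eps_n,\lambda_n}(v_n,b_n)\to0$. Along a subsequence $b_n\to b$, and $v_n$ converges in $\cW$ and locally in $C^1$ to some $v\in\cX_{\lambda_0}$. The coefficients of $T_{\eps_n}$ converge locally uniformly to those of $T_0=D\cN(0)$. By \eqref{decomp}, the pair $(v,b)$ satisfies the assumptions of Proposition \ref{kernel}, and so it is zero. Now \eqref{L} gives
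\begin{equation}\label{lim}
\re M_{\lambda_n}v_n+\chi T_{\eps_n}v_n\to0\ \text{ in }Y,\qquad (v_n)_*\to0,\qquad b_n\to0 .
\end{equation}

We claim that $|X|^{-1/2}v_n\to0$ uniformly on bounded sets. Otherwise, along a subsequence, $|v_n(X_n)|\ge cR_n^{1/2}$, where $c>0$ and $R_n=|X_n|\to0$. We may assume that $\eps_n/R_n\to\eps'\in[0,\infty]$ and that $R_n^{-1/2}v_n(R_n\,\cdot)$ converges in $C^1_{loc}(\overline\Pi\setminus\{0\})$. The limit $v$ is nonzero and is $\OO(|X|^{1/2})$. By \eqref{lim} it solves $\re(Xv_X)+T_{\eps'}v=0$. This contradicts Lemma \ref{liouville}.

Interpolating the claim with the bound $|X\partial_Xv_n|\le C|X|^{1/2}$, we find that $\chi T_{\eps_n}v_n\to0$ in $Y$. Then \eqref{lim} and Lemma \ref{model} show that the norm of $(v_n,b_n)$ tends to zero, which is a contradiction.
\end{proof}

\begin{proposition}\label{exist}
For every small $\eps>0$ there exist $\lambda\in[1,2]$ and $(v,b)\in\cX_\lambda\times\R$ such that \eqref{ansatz} gives a solution of \eqref{eig} and \eqref{B}. The norm of $(v,b)$ tends to zero as $\eps\to0$.
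\end{proposition}

\begin{proof}
Let $I=[\lambda_0-\delta,\lambda_0+\delta]$ and let $\eps$ be small. By Lemmas \ref{nonlinear} and \ref{inverse} and the contraction principle, for each $\lambda\in I$ the map $\cF_{\eps,\lambda}$ has exactly one zero $(v_\lambda,b_\lambda)$ in a small closed ball of fixed radius. Its norm tends to zero as $\eps\to0$, uniformly in $\lambda$.

This zero depends continuously on $\lambda$ in $\cW\times\R$. Indeed, let $\lambda_n\to\lambda$. By Lemma \ref{model} every subsequence of the corresponding zeros has a further subsequence that converges in $\cW\times\R$ and locally in $C^1$. The functions $E$ then converge in $\cW$ as well, because they too satisfy the bounds defining $\cW$ with strictly better exponents. The limit lies in the same ball of $\cX_\lambda\times\R$ and is a zero of $\cF_{\eps,\lambda}$. So it equals $(v_\lambda,b_\lambda)$.

Thus $\Lambda$, evaluated at this zero, is a continuous function of $\lambda\in I$. It is uniformly close to $\lambda_0$, so it maps $I$ into itself and has a fixed point.
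\end{proof}

\section{Properties of $\eta$ and $\varphi$}

We finish the proof of Theorem \ref{main} by returning to the physical variables. Let $w$ and $f$ be given by Proposition \ref{exist}. Then $w'=e^{b+\omega}w_0'$ has no zeros in $\overline S$. As $\eps\to0$, we have $w\to w_0$ uniformly on $\overline S$ and in $C^1$ on bounded subsets.

Near $t=+\infty$ we use the local coordinate $e^{-\zeta}$. By \eqref{Omegaas}, \eqref{approx} and \eqref{ansatz}, for a fixed $\eps$,
\begin{equation}\label{tip}
e^\zeta w'=\tfrac43e^b\eps^{-1/3}+\OO(e^{-t/2}).
\end{equation}
Let us map $S$ onto the unit disc by $\tanh(\zeta/2)$. On the closed disc $w$ is of class $C^{1,1/8}$ with nonvanishing derivative. The function $f$ is a bounded solution of a Neumann problem with a H\"older potential, and so $f\in C^{2,1/8}$. Its tangential derivative $f'$ vanishes only at the radial points, where $f\neq0$. Therefore \eqref{B} gives $h>0$, that is $|w|<1$, on the boundary and hence everywhere.

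Next we check that $\partial_t\arg w=\im(w'/w)$ is positive on $\sigma=-\pi/2$. For bounded $t$ and small $\eps$ this is inherited from $w_0$. For large $t$ the angle $\arg w$ is close to $0$, while $\arg w'$ is close to $\frac\pi2-\vartheta_\eps\in[\frac\pi6,\frac\pi2]$, uniformly for small $\eps$. By symmetry the whole boundary curve is transversal to the rays from the origin. It winds once around the origin, since it is uniformly close to the boundary of the lens. By the argument principle, $w$ is univalent and its image $D$ is star-shaped.

The cone over $D$ is therefore of the form $z<\eta_\eps(x,y)$, where $\eta_\eps$ is homogeneous of degree $1$ and negative outside the origin. Moreover, $\eta_\eps\to\eta_0$ uniformly on the unit circle. Together with $\varphi_\eps=r^{3/2}f$ it solves \eqref{sys}, and (a) holds.

To prove (b), we write \eqref{B} on the unit circle as
\[
|w'|=\frac{(1+|w|^2)\,|f'|}{2\,(2h-\frac94f^2)^{1/2}} .
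\]
Suppose that $w\in C^{k,1/8}$ near a boundary point other than the radial ones. Then $f\in C^{k+1,1/8}$ there. Hence $\log|w'|\in C^{k,1/8}$ on the boundary, and $w\in C^{k+1,1/8}$. So the solution is smooth for $y\ne0$. At the radial points we have $\omega-\omega_*=O(|s|^{3/4})$ and $\omega_s=O(|s|^{-5/4})$. Considering separately distances smaller and larger than $|s|^2$, we obtain $\omega\in C^{3/8}$. This gives (b).

By Proposition \ref{structure}, $f\ne0$ for $\sigma\ne0$ and $f_\sigma\ne0$ for $\sigma=0$. On the surface $|\nabla\varphi_\eps|^2=-2\eta_\eps$. Thus the velocity vanishes only at the origin. The pressure is homogeneous of degree $1$, vanishes on the surface, and satisfies $\Delta p=-|\nabla^2\varphi_\eps|^2$. On the sphere this means that $(\Delta_{S^2}+2)p\le0$ in $D$, and not identically zero. The function $h$ is positive on $\overline D$ and solves $(\Delta_{S^2}+2)h=0$. The strong minimum principle for $p/h$ gives $p>0$, which proves (c).

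Finally, letting $t\to+\infty$ in \eqref{B} and using \eqref{a} and \eqref{tip}, we find that at the boundary points with $x=0$
\[
2h=\frac9{64}\,a^2(1+w_+^2)^2e^{-2b}\eps^{2/3}=(2+o(1))\,\eps^{2/3}.
\]
This gives (d). A solution determines its conformal map $w$ and the number $a$. These determine $b$ by \eqref{a}, and then $\eps$ by \eqref{tip}. So different values of $\eps$ give different solutions, and Theorem \ref{main} is proved. \qed

\end{document}
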